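\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Oo}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathcal R}
\newcommand{\mm}{\operatorname{mm}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Spectra of analytic operators]{Spectra of semi-classical analytic operators and displacement of the real phase space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper answers, in any dimension, two questions about a semi-classical operator whose symbol is holomorphic in a tube. Which points of the pseudospectrum can be made eigenvalues by small analytic perturbations, which we allow to be matrix valued? How fast can the resolvent grow at the other points? Both answers are given by one symplectic invariant of the complex energy surface.

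A typical example, taken from Dencker--Sj\"ostrand--Zworski \cite{DSZ}, is
\begin{equation}\label{ex}
(hD_x)^2+ihD_x+x^2 .
\end{equation}
Its symbol takes every value inside a parabola, and the resolvent is exponentially large there. Yet the eigenvalues lie on $[1/4,\infty)$, because the shift $\xi\mapsto\xi-i/2$ makes the symbol real. The general method, due to Helffer--Sj\"ostrand \cite{HeSj}, is to deform the real phase space into a complex one on which the symbol avoids $z$, and to change the norm accordingly. It is used in \cite{DSZ} to exclude spectrum near non-trapping boundary points of the pseudospectrum.

Melin and Sj\"ostrand \cite{MS1} raised the problem of finding the best deformation, and warned that it might not be a smooth manifold. Precise spectral results are known in dimensions one and two under additional hypotheses, see \cite{MS2},\cite{HSVN},\cite{Re}. Optimal weights for exponentially small singular values of $\bar\partial$ on a surface were found in \cite{HSV}. We know of no earlier general description of the set that cannot be removed from the pseudospectrum.

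Let $J(x,\xi)=(\xi,-x)$, and write points of $\CC^{2n}$ as $\rho=X+iJ\eta$ with $X,\eta\in\RR^{2n}$. The imaginary part of the complex symplectic form is then $dX\wedge d\eta$. Put $\Omega_b=\{|\eta|<b\}$, and let $\|q\|_b$ be the supremum of $|q|$ on $\Omega_b$. We fix a bounded holomorphic function $p$ on $\Omega_a$ and put $P=p^w(x,hD)$.

Let $\Sigma(p)$ be the closure of $p(\RR^{2n})$, and $\Sigma_\infty(p)$ the set of limit points of $p$ at real infinity. We work in the union $\U$ of those components of $\CC\setminus\Sigma_\infty(p)$ which are not contained in $\Sigma(p)$. Elliptic operators such as \eqref{ex} are brought into this setting by passing to a resolvent \cite[\S3]{DSZ}.

Let $\E$ be the class of smooth functions $H\ge0$ on $\CC^{2n}$ with all derivatives bounded, such that $H$ is constant outside $\Omega_b$ for some $b<a$, and $H|_{\RR^{2n}}$ has compact support. The flow of $H$,
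\begin{equation}\label{flow}
\phi_t:\qquad \dot X=-\partial_\eta H,\quad\dot\eta=\partial_XH,
\end{equation}
moves $\RR^{2n}$ to a Lagrangian manifold $L_t\subset\Omega_b$. Let $c(H)\ge0$ be the upper spectral invariant of $L_1$, in the sense of Viterbo \cite{Vi}. It is a finite dimensional minimax value, written out in \eqref{cH}. We define
\begin{equation}\label{I}
\I(z)=\inf\Big\{c(H):\ H\in\E,\ \ c(H)<\inf_{p^{-1}(z)}H\Big\}\in[0,\infty],
\end{equation}
where $p^{-1}(z)$ is the \emph{complex} energy surface in $\Omega_a$, and
\[
\mathfrak S(p)=\{z\in\U:\ \I(z)=\infty\}.
\]
Thus $z\in\mathfrak S(p)$ means that $c(H)\ge\inf_{p^{-1}(z)}H$ for all $H\in\E$. This is a Lagrangian form of the \emph{heaviness} of Entov--Polterovich \cite{EP}, see also \cite{MVZ}.

Let $\B(\epsilon,m)$ be the set of holomorphic $m\times m$ matrix functions $q$ on $\Omega_{a-\epsilon}$ with $\|q\|_{a-\epsilon}\le\epsilon$, matrices having the operator norm. We let $P$ act componentwise on $L^2(\RR^n;\CC^m)$.

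\begin{thm}\label{t1}
The set $\mathfrak S(p)$ is closed in $\U$, and:

{\rm(i)} If $K\subset\U\setminus\mathfrak S(p)$ is compact, there are $\epsilon,h_0>0$ such that $\sigma(P+q^w)\cap K=\emptyset$ for all $h<h_0$, all $m$, and all $q\in\B(\epsilon,m)$.

{\rm(ii)} If $z\in\mathfrak S(p)$ and $\epsilon>0$, there are $m$ and $h_0>0$ such that, for every $h<h_0$, $z$ is an eigenvalue of $P+q^w$ for some $q\in\B(\epsilon,m)$.
\end{thm}

In particular, for any operator with symbol $p+\Oo(h)$ in the tube, all limit points of eigenvalues in $\U$ belong to $\mathfrak S(p)$. No assumption of principal type, integrability or closeness to a self-adjoint operator is made.

Outside $\mathfrak S(p)$ the value of $\I$ is the exact exponent of the resolvent. Put
\[
\R_{\epsilon,m}(z,h)=\sup\{\|(P+q^w-z)^{-1}\|:\ q\in\B(\epsilon,m)\},
\]
the norm being $\infty$ when there is no inverse.

\begin{thm}\label{t2}
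Let $z\in\U$.

{\rm(i)} If $s>\I(z)$, there are $\epsilon,h_0>0$ such that $\R_{\epsilon,m}(z,h)\le e^{s/h}$ for all $h<h_0$ and all $m$.

{\rm(ii)} If $s<\I(z)$ and $\epsilon>0$, there are $m$ and $h_0>0$ such that $\R_{\epsilon,m}(z,h)>e^{s/h}$ for all $h<h_0$.
\end{thm}

The next result concerns the scalar operator $P$ alone. It says exactly how far the method of changing norms can go. Consider $h$-dependent norms $\|\cdot\|_*$ on $L^2(\RR^n)$, not necessarily Hilbertian, in which the analytic calculus and the resolvent are both bounded:
\begin{equation}\label{norm}
\|u\|\le\|u\|_*\le e^{s/h}\|u\|,\qquad
\|q^w\|_*\le C\|q\|_b,\qquad \|(P-z)^{-1}\|_*\le C .
\end{equation}
Here $q$ runs over all bounded holomorphic scalar functions on $\Omega_b$, and $b<a$ and $C$ are independent of $h$.

\begin{thm}\label{t3}
Let $z\in\U$. If $s>\I(z)$, norms satisfying \eqref{norm} exist for all small $h$. Conversely, if they exist for a sequence $h\to0$, then $\I(z)\le s$.
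\end{thm}

Finally we give a geometric upper bound for $\I$, and a lower bound for the resolvent which involves no perturbation.

\begin{thm}\label{t4}
Let $z\in\U$.

{\rm(i)} Suppose that the time one map of a Hamiltonian $G\in C_c^\infty([0,1]\times\Omega_a;\RR)$, defined as in \eqref{flow}, moves $\RR^{2n}$ off $p^{-1}(z)$. Then
\[
\I(z)\le\int_0^1(\max G_t-\min G_t)\,dt .
\]

{\rm(ii)} There is $c_1>0$, depending only on $p$ and $a$, such that for all $r>0$
\[
\liminf_{h\to0}\ h\log\sup_{|z'-z|\le r}\|(P-z')^{-1}\|\ \ge\ \min(\I(z),c_1r).
\]
\end{thm}

So any Hamiltonian displacement inside the tube excludes spectrum, and its Hofer energy bounds the resolvent. For instance, let $G\in C_c^\infty(\RR^{2n};\RR)$, $|\nabla G|<a$, and suppose that $p\ne z$ on
\[
\Lambda_G=\{X+iJ\nabla G(X)\}.
\]
Cutting off $G$ in $\eta$ we get $\I(z)\le\max G-\min G$. There is no condition on the Hessian of $G$, and $\Lambda_G$ need not be an IR-manifold. With \cite[Lemma 4.3]{DSZ} this recovers the analytic part of \cite[Theorem 3]{DSZ}. For \eqref{ex} and $a>1/2$, a weight equal to $x/2$ on a large ball, together with Theorem \ref{t1}(i), shows that $\mathfrak S$ corresponds exactly to $[1/4,\infty)$.

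We stress what is not proved. In parts (ii) of Theorems \ref{t1} and \ref{t2} the perturbation depends on $h$, as is usual for pseudospectra. Its size $m$ is independent of $h$ but may be large, and we do not know whether $m=1$ always suffices. We also say nothing about the density of eigenvalues.

In the proofs the spaces of \cite{HeSj} are replaced by Witten complexes \cite{Wi} built on a generating function of $L_t$. Their relation to minimax values is familiar from Witten Laplacians, see \cite{LNV}. The argument of \S\ref{s3} was suggested by the microlocal theory of sheaves \cite{KS}, in particular by Tamarkin's separation theorem \cite{Ta} and its quantitative form \cite{AI}, but no sheaf theory is used. In \S\ref{s4} we build norms from products of operators, following Rota--Strang \cite{RS}. Matrices enter there much as in Paulsen's similarity theorem \cite{Pa}. In \S\ref{s5} we recover a classical Hamiltonian from such a norm, and \S\ref{s6} completes the proofs.

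\section{Review of quantization and generating functions}

\subsection{Quantization}
We refer to \cite{Zw} for the Weyl calculus. With $\hat X=(x,hD_x)$,
\begin{equation}\label{comm}
[\hat X_j,q^w]=ih\,(J\partial q)_j^w,\qquad \hat X_jq^w+q^w\hat X_j=2(X_jq)^w .
\end{equation}
Let $S(1)$ be the class of symbols with all derivatives bounded. Their quantizations are bounded on $L^2$, with bounds independent of the size of the matrices in the matrix valued case. For scalar $q\in S(1)$ we have $\|q^w\|\le\sup|q|+\Oo(h^{1/2})$. If also $\nabla\ell\in S(1)$, then $\ell^wq^w$ and $q^w\ell^w$ differ from $(\ell q)^w$ by operators with symbols in $hS(1)$.

If $y$ is a group of variables and $\Theta=1+|y|^2+|hD_y|^2$, then $\Theta^{-N}q^w\Theta^N=q^w+\Oo(h)$ for $q\in S(1)$. So all these bounds also hold for the norm $\|\Theta^{-N}\cdot\|_{L^2}$.

Let $e_X$ be the normalized Gaussian coherent state at $X\in\RR^{2n}$. For $\chi\in C_c^\infty(\RR^{2n})$ put $\chi^W=(2\pi h)^{-n}\int\chi(X)\langle\cdot,e_X\rangle e_X\,dX=\chi^w+\Oo(h)$. Given $z\in\U$, choose a real $\chi$ equal to $1$ on a large ball. Quantizing $(1-\chi)/(p-z)$ gives
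\begin{equation}\label{ell}
\|u\|\le C\|(P+q^w-z)u\|+C\|\chi^Wu\|,\qquad q\in\B(\epsilon,m),
\end{equation}
and the same estimate for the adjoint, for $\epsilon$ and $h$ small independently of $m$. The same parametrix shows that $P+q^w-z$ is Fredholm. Its index is $0$, since we can deform $q$ to $0$ and move $z$ within $\U$ to a point outside $\Sigma(p)$.

\subsection{Generating functions}
We use Chaperon's broken trajectories \cite{Ch}. Let $H\in\E$. For small $\tau\ge0$ there is $f_\tau\in C_b^\infty$, smooth in $\tau$, such that $\phi_\tau(X,\eta)=(X',\eta')$ if and only if
\[
X'=X-\partial_{\eta'}f_\tau(X,\eta'),\qquad \eta'=\eta+\partial_Xf_\tau(X,\eta').
\]
It satisfies $f_0=0$ and $\partial_\tau f_\tau(X,\eta')=H(X',\eta')$. Fix a large integer $M$. For $0\le t\le1$ put
\begin{equation}\label{F}
F_t(X,w)=\sum_{j=1}^M\Big((X_j-X_{j-1})\cdot\eta_j+f_{t/M}(X_{j-1},\eta_j)\Big)=X\cdot\eta+S_t(w).
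\end{equation}
Here the subscripts label points of $\RR^{2n}$, we have set $X_M=X$ and $\eta=\eta_M$, and
\[
w=(X_0,\dots,X_{M-1},\eta_*),\qquad\eta_*=(\eta_1,\dots,\eta_M).
\]
The functions $S_t-S_0$ and $g_t=\partial_tS_t$ belong to $C_b^\infty$, and both are $\ge0$.

The real points outside $\supp(H|_{\RR^{2n}})$ are minima of $H$, hence fixed by $\phi_t$. So $\bigcup_{t\le 1}L_t$ is the union of $\RR^{2n}$ and a compact subset of $\Omega_b$.

\begin{lem}\label{near}
For all $t,X,w$ there is $\rho'\in L_t$ such that
\[
|X+iJ\eta-\rho'|+|g_t(w)-H(\rho')|\le C|\partial_wF_t(X,w)|.
\]
\end{lem}

\begin{proof}
Let $\delta=|\partial_wF_t|$ and $\eta_0=0$. The components of $\partial_wF_t$ are the errors in the equations which define $\phi_{t/M}(X_{j-1},\eta_{j-1})=(X_j,\eta_j)$. Hence $(X_j,\eta_j)=\phi_{jt/M}(X_0,0)+\Oo(\delta)$. Moreover $g_t=M^{-1}\sum_jH(X_j,\eta_j)+\Oo(\delta)$, and $H$ is constant along its flow. Take $\rho'=\phi_t(X_0,0)$.
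\end{proof}

Let $Q$ be a non-degenerate quadratic form on a real vector space $V$, and let $\Phi-Q\in C_b^\infty$. For large $C$ the real homology of the pair $(V,\{\Phi<-C\})$ is one dimensional. The \emph{minimax} $\mm(\Phi)$ is the infimum of all $\lambda$ such that the generator comes from $\{\Phi<\lambda\}$. We use the following standard facts (\cite{Vi},\cite{We},\cite[Appendix B]{Ro}):
\begin{itemize}
\item $\mm(\Phi)$ is a critical value, and $|\mm(\Phi)-\mm(\Phi')|\le\sup|\Phi-\Phi'|$;
\item it is unchanged by linear changes of variables, and by adding a non-degenerate quadratic form in new variables;
\item $\mm(-\Phi)=-\mm(\Phi)$, since the coefficients form a field.
\end{itemize}
We define
\begin{equation}\label{cH}
c(H)=\sup_{\kappa>0}\ \mm\big(F_1-\kappa|X|^2/2\big),
\end{equation}
the minimax being taken in all the variables $(X,w)$. Only this formula is used, and the proofs are valid for any choice of $M$.

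In the coordinates $X$, $v_j=X_j-X_{j-1}$, $\eta_j$, we have $F_0=\sum v_j\cdot\eta_j$. The form $F_0-\kappa|X|^2/2$ is negative definite on $V_-$ and positive definite on $V_+$, where
\[
V_-=\{v_j=-\eta_j\ \forall j\},\qquad V_+=\{X=0,\ v_j=\eta_j\ \forall j\}.
\]

\begin{lem}\label{mu}
Let $\Phi=F_1-\kappa|X|^2/2$. If $\lambda>\mm(\Phi)$, there is a closed form $\mu_-$ supported in $\{\Phi\le\lambda\}$. If $\lambda<\mm(\Phi)$, there is a closed form $\mu_+$ supported in $\{\Phi\ge\lambda\}$. The form $\mu_\pm$ has coefficients in $C_b^\infty$, is supported within bounded distance of $V_\pm$, and has integral of modulus $1$ over every affine plane complementary to $V_\pm$.
\end{lem}

\begin{proof}
If $\lambda>\mm(\Phi)$, there is a finite smooth chain $\beta$ such that the cycle $V_-+\partial\beta$ lies in $\{\Phi<\lambda\}$. Convolve its current with a mollifier of small support. For $\mu_+$ apply this to $-\Phi$.
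\end{proof}

\subsection{Transport of forms}
Let $\varepsilon_\alpha$ denote exterior multiplication by the elements of a basis of a finite dimensional space, and $\iota_\alpha$ the dual contractions. If $\D=\sum d_\alpha\varepsilon_\alpha$ and $B=\sum B_\alpha\iota_\alpha$ have operator coefficients, then
\begin{equation}\label{hom}
\D B+B\D=\sum_\alpha d_\alpha B_\alpha-\sum_{\alpha,\beta}[d_\alpha,B_\beta]\,\iota_\beta\varepsilon_\alpha .
\end{equation}

In the next lemma $h$ is fixed. The $d_\alpha$ have symbols with gradient in $S(1)$ and act on tempered distributions in variables that include $w$.

\begin{lem}\label{trans}
Let $\D_0^2=0$, $E_t=e^{\pm(S_t-S_0)/h}$ and $\D_t=E_t\D_0E_t^{-1}$. Suppose that $B_t$ and $C_t=\D_tB_t+B_t\D_t$ have symbols in $S(1)$, continuous in $t$. Given $U_0$, let $U_t$ solve
\begin{equation}\label{ode}
h\dot U_t=(\pm g_t-C_t)U_t+B_t\varphi_t,\qquad\varphi_t=E_t\D_0U_0 .
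\end{equation}
Then $U_1=E_1(U_0-\D_0\beta)$ for a tempered form $\beta$. The same is true within the space of forms supported in a fixed closed set, if all the operators preserve that space and $\D_0^2=0$ on it.
\end{lem}

\begin{proof}
The equation is a bounded linear ODE in each polynomially weighted Sobolev space. Put $\tilde U=E_t^{-1}U_t$, $\tilde B=E_t^{-1}B_tE_t$ and $\tilde C=\D_0\tilde B+\tilde B\D_0$. Then $h\partial_t\tilde U=-\tilde C\tilde U+\tilde B\varphi_0$. Since $\tilde C$ commutes with $\D_0$ and $\D_0\varphi_0=0$, the form $r=\D_0\tilde U-\varphi_0$ satisfies $h\dot r=-\tilde Cr$ and $r(0)=0$. So $r=0$, and therefore $h\partial_t\tilde U=-\D_0\tilde B\tilde U$. Integrate in $t$.
\end{proof}

We write $\delta_*$ for the current of integration over the plane $\{\eta_*=0\}$, that is, $\delta(\eta_*)$ times the product of the differentials of the components of $\eta_*$. On that plane $F_0=S_0=0$.

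\section{Upper bound on the resolvent}\label{s3}

\begin{prop}\label{upper}
Let $z\in\U$, $H\in\E$ and $c(H)<s<\inf_{p^{-1}(z)}H$. There are $\epsilon,h_0>0$ such that
\[
\|u\|\le e^{s/h}\|(P+q^w-z)u\|
\]
for all $h<h_0$, all $m$, all $q\in\B(\epsilon,m)$ and all $u\in L^2(\RR^n;\CC^m)$.
\end{prop}

Choose $s<T<T'<\inf_{p^{-1}(z)}H$, and $b<b_1<b_2<b_3<a$ with $H$ constant outside $\Omega_b$. Take real cut-off functions of $\eta$ as follows: $\theta,\theta_1\in C_c^\infty(\{|\eta|<b_2\})$, with $\theta=1$ for $|\eta|\le b_1$ and $\theta_1=1$ on $\supp\theta$; and $\theta_2\in C_c^\infty(\{|\eta|<b_3\})$, with $\theta_2=1$ near $\{|\eta|\le b_2\}$. We assume $2\epsilon<a-b_3$. All constants below are independent of $m$, $q$ and $\epsilon$.

\subsection{A complex attached to $F_t$}
We quantize in the variables $(x,w)$, with dual variables $(\xi,w^*)$, and write $X=(x,\xi)$. For each scalar coordinate $w_\alpha$, $\alpha\ge1$, put
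\[
\ell_\alpha=iw^*_\alpha+\partial_{w_\alpha}F_t(X,w)+\tfrac i2(J\eta)_\alpha,\qquad d_\alpha=\ell_\alpha^w .
\]
The last term of $\ell_\alpha$ is present only when $w_\alpha$ is a component of $\eta=\eta_M$. For those components,
\[
d_\alpha=h\partial_{w_\alpha}+\hat X_\alpha+\tfrac i2(J\eta)_\alpha+\partial_{w_\alpha}S_t .
\]
Put also
\[
\ell_0=\theta_2(\eta)\big(p(X+iJ\eta)-z\big),\qquad d_0=\big(\ell_0+\theta_2(\eta)q(X+iJ\eta)\big)^w=\ell_0^w+\Oo(\epsilon).
\]
Since $[\hat X_j,\hat X_k]=ihJ_{jk}$, the operators $d_\alpha$ with $\alpha\ge1$ commute. They also commute with $d_0$ where $\theta_2=1$. This follows from \eqref{comm}, because the $\eta$-gradient of $(p+q)(X+iJ\eta)$ is $-iJ\partial(p+q)$.

Let $\varepsilon_\alpha=dw_\alpha\wedge$ for $\alpha\ge1$, adjoin one more generator $\varepsilon_0$, and set $\D_t=\sum_{\alpha\ge0}d_\alpha\varepsilon_\alpha$. On forms supported in $\{|\eta|\le b_2\}$ we then have $\D_t^2=0$. Also $\D_t=E_t\D_0E_t^{-1}$ with $E_t=e^{-(S_t-S_0)/h}$.

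We give these forms the norm $\|\Theta^{-N}U\|_{L^2(x,w)}$, where $\Theta=1+|w|^2+|hD_w|^2$ and $N$ is large. Put $f=(P+q^w-z)u$ and $U_0=u\otimes\delta_*$. The operators $d_\alpha$ in the directions $X_0,\dots,X_{M-1}$ annihilate $U_0$ at $t=0$, so $\D_0U_0=\varepsilon_0(f\otimes\delta_*)$. Since $0<E_t\le1$, Sobolev embedding gives
\begin{equation}\label{data}
\|U_0\|\le Ch^{-C}\|u\|,\qquad\|\varphi_t\|\le Ch^{-C}\|f\| .
\end{equation}

\subsection{The homotopy}
Choose a smooth $\psi\ge0$ on $\RR$, equal to $T$ on $[0,T]$ and to $0$ on $[T',\infty)$. Then $g_t+\psi(g_t)\ge T$. Write $\ell=(\ell_\alpha)_{\alpha\ge0}$, and let $\ell'$ consist of those $\ell_\alpha$, $\alpha\ge1$, for which $w_\alpha$ is not a component of $\eta$. We claim that, for some $c>0$ and uniformly in $t$,
\begin{equation}\label{lower}
|\ell|\ge c\ \text{ on }\supp\big(\theta\,\psi(g_t)\big),\qquad |\ell'|\ge c\ \text{ on }\supp(1-\theta).
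\end{equation}

For the first bound note that $\Re\ell_\alpha=\partial_{w_\alpha}F_t$ for $\alpha\ge1$. Fix $T''$ with $T'<T''<\inf_{p^{-1}(z)}H$. If $\partial_wF_t$ is small and $g_t\le T'$, then by Lemma \ref{near} the point $X+iJ\eta$ is close to the set $\{H\le T''\}\cap\bigcup_tL_t$. This set is closed, disjoint from $p^{-1}(z)$, and real outside a compact set. As $z\notin\Sigma_\infty(p)$, the function $|p-z|$ is bounded below near it. Hence so is $|\ell_0|$.

For the second bound note that $\ell'$ does not depend on $X$, so we may choose $X$ with $\partial_\eta F_t=0$. If $\ell'$ is small, Lemma \ref{near} then gives $|\eta|<b_1$.

By \eqref{lower} the following operator has its symbol in $S(1)$:
\[
B_t=\theta_1\sum_{\alpha\ge0}\Big(\frac{\theta\,\psi(g_t)\,\bar\ell_\alpha}{|\ell|^2}\Big)^w\iota_\alpha
+\sum_{\ell_\alpha\in\ell'}\Big(\frac{(1-\theta)\,\psi(g_t)\,\bar\ell_\alpha}{|\ell'|^2}\Big)^w\iota_\alpha .
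\]
It preserves support in $\{|\eta|\le b_2\}$. For the first sum this is due to the factor $\theta_1$. The symbols in the second sum do not depend on the variable dual to $\eta$.

By \eqref{hom} and the calculus, $C_t=\psi(g_t)+\Oo(h+\epsilon)$. So for small $h$ and $\epsilon$,
\[
\Re\langle(g_t+C_t)U,U\rangle\ge s\|U\|^2 .
\]
Solve \eqref{ode} with the lower sign. Gronwall's inequality and \eqref{data} give
\begin{equation}\label{U1}
\|U_1\|\le Ch^{-C}\big(e^{-s/h}\|u\|+\|f\|\big).
\end{equation}

\subsection{Recovering $u$}
Let $X^0\in\supp\chi$, with $\chi$ as in \eqref{ell}, and put $e(\eta)=e^{\eta\cdot\hat X/h}e_{X^0}$. This is a multiple of $e_{X^0+\eta}$, and
\[
h\partial_\eta e(\eta)=\big(\hat X-\tfrac i2J\eta\big)e(\eta),\qquad \|e^{S_t(w)/h}e(\eta)\|=e^{F_t(X^0+\eta/2,\,w)/h}.
\]
Let $\Pi_tU$ be obtained from $U$ by discarding the terms which contain $\varepsilon_0$ and forming $e^{S_t/h}\langle U,e(\eta)\rangle_{L^2(x)}$. It is a $\CC^m$-valued current in $w$. The first identity above gives $\Pi_t\D_t=h\,d\,\Pi_t$. Hence Lemma \ref{trans} yields
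\begin{equation}\label{Pi}
\Pi_1U_1=\langle u,e_{X^0}\rangle\,\delta_*-h\,d\,\Pi_0\beta ,
\end{equation}
where all terms are supported in $\{|\eta|\le b_2\}$.

Choose $c(H)<\lambda<s'<s$. Then choose $\kappa$ so small that $\lambda+\kappa|X^0+\eta/2|^2/2\le s'$ for all $X^0\in\supp\chi$ and $|\eta|\le a$. Let $\mu$ be the pull-back of the form $\mu_-$ of Lemma \ref{mu} under $w\mapsto(X^0+\eta/2,w)$. On $\supp\mu\cap\{|\eta|\le a\}$ we have
\[
F_1(X^0+\eta/2,w)\le s',\qquad F_t(X^0+\eta/2,w)\le C-|w|^2/C .
\]
The second inequality holds because $\mu_-$ is supported near $V_-$ and $X^0+\eta/2$ is bounded.

Thus $\theta_2\,e^{S_t/h}e(\eta)\otimes\mu$ is a Schwartz form. For $t=1$ its seminorms are $\Oo(h^{-C}e^{s'/h})$. We may therefore pair \eqref{Pi} with $\mu$, and the exact term contributes nothing. The plane $\{X=X^0,\ \eta_*=0\}$ is complementary to $V_-$, so $|\int\delta_*\wedge\mu|=1$. By \eqref{U1},
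\[
|\langle u,e_{X^0}\rangle|\le Ch^{-C}e^{s'/h}\big(e^{-s/h}\|u\|+\|f\|\big),\qquad X^0\in\supp\chi .
\]
The same bound follows for $\|\chi^Wu\|$. Insert it in \eqref{ell}. Since $s'<s$, the term with $\|u\|$ is absorbed for small $h$, and Proposition \ref{upper} follows. \qed

\section{Construction of norms}\label{s4}

In this section and the next, $R=(P-z)^{-1}$.

We need symbol norms which lose no derivatives under composition, and we use Sj\"ostrand's algebra \cite{Sj}. Let $\sum_{k\in\mathbb Z^{2n}}\varrho(\cdot-k)=1$ with $0\le\varrho\in C_c^\infty$. For $q$ holomorphic in $\Omega_b$ put
\[
|q|_b=\sup_{|Y|<b}\ \sum_k\|\varrho(D-k)\,q(\cdot+iY)\|_{L^\infty(\RR^{2n})}.
\]
Then $|1|_b=1$, and $\|q\|_b\le|q|_b\le C_{b,b'}\|q\|_{b'}$ for $b<b'$. Uniformly for $|h|\le1$ the Weyl product satisfies the first estimate below, and the second holds for $0<h\le1$:
\begin{equation}\label{alg}
|q_1\#_hq_2|_b\le C|q_1|_b|q_2|_b,\qquad\|q^w\|\le C|q|_b .
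\end{equation}
Indeed, each $\varrho(D-k)q$ is $e^{ik\cdot X}$ times a function whose derivatives are controlled by its supremum. The exponential is quantized to a unitary translation. The Weyl product of the $k$-th and $l$-th pieces has its Fourier transform supported within bounded distance of $k+l$.

Next,
\[
p\#_hq-q\#_hp=\frac i2\int_{-h}^h\sum_{j,k}J_{jk}\,\partial_jp\,\#_\tau\,\partial_kq\,d\tau ,
\]
and Cauchy's formula gives $|\partial q|_b\le C(b'-b)^{-1}|q|_{b'}$. Let $b_0<b<a$, and let $q_j$ be the symbol of $\operatorname{ad}_P^jq^w$. Dividing $[b_0,(b_0+b)/2]$ into $j$ equal parts, we obtain
\begin{equation}\label{ad}
|q_j|_{b_0}\le C(C_1jh)^j\|q\|_b ,
\end{equation}
where $C_1$ depends only on $p$, $b_0$ and $b$.

The next lemma improves a resolvent bound with a small exponent to a uniform bound in a new norm.

\begin{lem}\label{ren}
Let $b_0<b<a$. There is $c_0>0$, depending only on $p,b_0,b$, with the following property. Let $r>0$ and $0\le\lambda\le c_0r$. Suppose that $\|\cdot\|_1$ is a norm on $L^2$ with
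\[
\|q^w\|_1\le C|q|_{b_0},\qquad\|(2rR)^l\|_1\le Ce^{\lambda/h}\quad(l\ge0).
\]
Then $\|u\|_2=\sup_{l\ge0}\|(rR)^lu\|_1$ satisfies, for small $h$ and with $C'$ independent of $h$,
\[
\|u\|_1\le\|u\|_2\le Ce^{\lambda/h}\|u\|_1,\qquad\|R\|_2\le1/r,\qquad\|q^w\|_2\le C'\|q\|_b .
\]
\end{lem}

\begin{proof}
Only the last bound needs proof. Let $\|q\|_b\le1$ and $A=rR$. Let $\gamma(l,j)$ be the norm of $A^lq_j^w$ from $\|\cdot\|_2$ to $\|\cdot\|_1$. We must bound $\gamma(l,0)$ uniformly in $l$. By \eqref{ad},
\begin{equation}\label{ap}
\gamma(0,j)\le C(C_1jh)^j,\qquad\gamma(l,j)\le Ce^{\lambda/h}2^{-l}(C_1jh)^j .
\end{equation}
Since $Aq_j^w=q_j^wA-r^{-1}Aq_{j+1}^wA$ and $\|A\|_2\le1$, we also have
\begin{equation}\label{rec}
\gamma(l,j)\le\gamma(l-1,j)+r^{-1}\gamma(l,j+1),\qquad l\ge1 .
\end{equation}
Put $\delta=1/(8eC_1)$, $c_0=\delta\log2$ and $L=\lfloor\delta r/h\rfloor$. Then $e^{\lambda/h}2^{-L}\le2$, so \eqref{ap} settles the case $l>L$.

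For $1\le l\le L$, iterate \eqref{rec} from $(l,0)$ until the first index is $0$ or the second is $L$. There are $\binom{l+j-1}{j}$ paths ending at $(0,j)$, and at most $4^L$ paths of the second kind. Since $\binom{l+j-1}jj^j\le(e(l+j))^j$, we get
\[
\gamma(l,0)\le C\sum_{j<L}(2eC_1\delta)^j+Ce^{\lambda/h}(4C_1\delta)^L\le C' .\qedhere
\]
\end{proof}

\begin{prop}\label{build}
Let $0<\epsilon<\min(1,a)$ and $0\le s<s'$. There are $m$, $C$ and $h_0>0$ with the following property. If $h<h_0$ and $\R_{\epsilon,m}(z,h)\le e^{s/h}$, then there is a norm satisfying \eqref{norm}, with $b=a-\epsilon/2$ and with $s'$ in place of $s$.
\end{prop}

\begin{proof}
Put $b_0=a-\epsilon$ and $r=\epsilon/4$. Choose $\lambda>0$ with $2\lambda\le c_0r$ and $s+4\lambda<s'$, and then $m\ge(s+1)/\lambda$.

Let $|z_j-z|\le2r$, and let $k_j$ be scalar symbols with $|k_j|_{b_0}\le1$. The bidiagonal matrix $q$ with diagonal entries $z-z_j$ and superdiagonal entries $2rk_j$ belongs to $\B(\epsilon,m)$. Taking $k_j=0$ shows that each $P-z_j$ is invertible. In general, the $(1,i)$ entry of $(P+q^w-z)^{-1}$ is
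\[
\pm(2r)^{i-1}(P-z_1)^{-1}k_1^w(P-z_2)^{-1}\cdots k_{i-1}^w(P-z_i)^{-1}.
\]
Cauchy's inequalities in $z_1,\dots,z_i$ give
\[
\|(2rR)^{l_1}k_1^w(2rR)^{l_2}\cdots k_{i-1}^w(2rR)^{l_i}\|\le e^{s/h},\qquad i\le m,\quad l_j\ge1 .
\]
Call $(2rR)^lk^w$ a \emph{block} if $l\ge0$ and $|k|_{b_0}\le1$. We use \eqref{alg} to merge adjacent symbols and to bound the symbols at the two ends. It follows that a product of at most $m$ blocks has norm at most $C_me^{s/h}$.

Define
\[
\|u\|_0=\sup e^{-j\lambda/h}\|W_1\cdots W_ju\|,
\]
the supremum being over $j\ge0$ and all blocks $W_1,\dots,W_j$. For small $h$ we have $C_me^{(s-m\lambda)/h}\le1$. Grouping the blocks $m$ at a time, we get $\|u\|\le\|u\|_0\le C_me^{s/h}\|u\|$. Every block has norm at most $e^{\lambda/h}$ for $\|\cdot\|_0$.

Now put $\|u\|_1=\sup\{\|k^wu\|_0:|k|_{b_0}\le1\}$. Then
\[
\|u\|_0\le\|u\|_1\le e^{\lambda/h}\|u\|_0,\qquad\|k^w\|_1\le C|k|_{b_0},\qquad\|(2rR)^l\|_1\le e^{2\lambda/h}.
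\]
Lemma \ref{ren} gives a norm with the required operator bounds, and with
\[
\|u\|\le\|u\|_2\le C_me^{(s+3\lambda)/h}\|u\|\le e^{s'/h}\|u\|.\qedhere
\]
\end{proof}

\section{The obstruction to a change of norms}\label{s5}

\begin{prop}\label{obs}
Let $z\in\U$. If norms satisfying \eqref{norm} exist for a sequence $h\to0$, then $\I(z)\le s$.
\end{prop}

Let $C_0$ be the constant in \eqref{norm}. A \emph{word} is a finite product, possibly empty, of the operators $R/C_0$ and $q^w/C_0$ with $\|q\|_b\le1$. We only use the following consequence of \eqref{norm}:
\begin{equation}\label{words}
\|W\|_{L^2\to L^2}\le e^{s/h}\quad\text{for every word }W .
\end{equation}

Choose $b<b_1<b_2<a$, and $0<r<1/(4C_0)$ so small that $|p-z|>r$ near real infinity. Put
\begin{equation}\label{H}
H=T\big(1-\chi_1(|p-z|)\,\chi_2(|\eta|)\big),\qquad T>s .
\end{equation}
Here $\chi_1,\chi_2$ are smooth with values in $[0,1]$. The function $\chi_1$ vanishes near $0$ and equals $1$ on $[r,\infty)$. The function $\chi_2$ equals $1$ on $[0,b_1]$ and vanishes on $[b_2,\infty)$. Then $H\in\E$ and $H=T$ on $p^{-1}(z)$. So it suffices to prove that $c(H)\le s$.

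\subsection{The Witten complex}
We now use forms on the whole $(X,w)$-space, with
\[
\D_t=h\,d-dF_t\wedge\ =E_t\D_0E_t^{-1},\qquad E_t=e^{(S_t-S_0)/h}.
\]
We identify each coefficient of a form with the kernel $U(x,x',w)$ of its Weyl quantization in $X$. Operators on $L^2(\RR^n)$, in particular words and $\hat X$, act by composition on the left, that is, in the variable $x$.

For a symbol $\gamma(X,w,w^*)$, let $\gamma^e$ be its Weyl quantization in the other variables $(x',w)$, with $X=(x',-\xi')$. Thus $X_j^e$ is composition on the right with $\hat X_j$. The operators $\gamma^e$ commute with all operators in $x$. Let $\Theta=1+|(x',w)|^2+|hD_{(x',w)}|^2$, take $N$ large, and put
\[
\|U\|=\|\Theta^{-N}U\|_{L^2(x,x',w)},\qquad |||U|||=\sup_W\|WU\| ,
\]
where $W$ runs over all words. By \eqref{words}, $\|U\|\le|||U|||\le e^{s/h}\|U\|$. For $|||\cdot|||$ every word has norm at most $1$, and $\gamma^e$ obeys the same bounds as for $\|\cdot\|$. From now on operator estimates refer to $|||\cdot|||$.

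By \eqref{comm}, multiplication by $X$ is $(\hat X+X^e)/2$, and $h\partial_X=iJ(\hat X-X^e)$. With $\rho=X+iJ\eta$, the $dX$- and $d\eta$-components of $\D_t$ are therefore
\begin{align*}
h\partial_X-\eta&=iJ(\hat X-\rho^e),\\
h\partial_\eta-X-\partial_\eta S_t&=-\tfrac12(\hat X-\rho^e)+\big(h\partial_\eta-X^e-\tfrac i2J\eta-\partial_\eta S_t\big).
\end{align*}
Replace the covectors $dX_j$ by $i\sum_kJ_{kj}\,dX_k-\frac12d\eta_j$, where $j,k$ label scalar components of $X$ and $\eta$, and keep the $dw_\alpha$. In this basis
\begin{equation}\label{D2}
\D_t=\sum_{j=1}^{2n}(\hat X_j-\rho_j^e)\,\varepsilon_j+\sum_\alpha\ell_\alpha^e\,\varepsilon_\alpha,\qquad
\ell_\alpha=iw_\alpha^*-\partial_{w_\alpha}F_t-\tfrac i2(J\eta)_\alpha ,
\end{equation}
with the same convention for the last term as in \S\ref{s3}.

\subsection{The homotopy}
We shall show that multiplication by $g_t$ is null-homotopic up to a small error. The set $\supp H\cap\bigcup_tL_t$ is compact. Hence there is $H_0\in C_c^\infty(\CC^{2n})$, with $\supp H_0\subset\supp H$, which equals $H$ on every $L_t$.

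\begin{lem}\label{A}
There are operators $A_j(\rho)$ in the variable $x$, smooth in $\rho$ and supported in $\supp H_0$, such that
\[
A_j=\Oo(1),\qquad[\hat X_k,A_j]=\Oo(h),\qquad\sum_j(\hat X_j-\rho_j)A_j(\rho)=H_0(\rho)+\Oo(h).
\]
The estimates also hold for all derivatives in $\Re\rho$ and $\Im\rho$. For fixed $h$ the $A_j$ have symbols in $S(1)$.
\end{lem}

\begin{proof}
By a finite partition of unity it suffices to solve the problem with $1$ in place of $H_0$, near each point $\rho^0\in\supp H_0$.

Suppose first that $|\Im\rho^0|\ge b_1$, and let $v=\Im\rho^0/|\Im\rho^0|$. For $\rho$ near $\rho^0$, the function $k_\rho(X)=(v\cdot(X-\rho))^{-1}$ and its derivatives are bounded on $\Omega_b$. Take $A_j=v_jk_\rho^w$ and use \eqref{comm}.

Otherwise $|\Im\rho^0|<b_1$, and \eqref{H} gives $|p(\rho^0)-z|\le r$. For $\rho$ near $\rho^0$, the Neumann series in $R$ shows that $R_\rho=(P-p(\rho))^{-1}$ is $\Oo(1)$ together with its $\rho$-derivatives. Also $[\hat X_k,R_\rho]=-R_\rho[\hat X_k,P]R_\rho=\Oo(h)$. The functions
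\[
k_{j,\rho}(X)=\int_0^1\partial_jp\big(\rho+\tau(X-\rho)\big)\,d\tau
\]
and their derivatives are bounded on $\Omega_b$, and $\sum_j(X_j-\rho_j)k_{j,\rho}=p(X)-p(\rho)$. By \eqref{comm},
\[
\sum_j(\hat X_j-\rho_j)k_{j,\rho}^w=P-p(\rho)+\Oo(h).
\]
Take $A_j=k_{j,\rho}^wR_\rho$. For fixed $h$ its symbol is in $S(1)$ by Beals's theorem.
\end{proof}

We quantize such operator valued functions of $\rho=X+iJ\eta$ by Fourier inversion:
\[
A(\rho)=\int\hat A(\nu)e^{i\nu\cdot(X,\eta)}d\nu,\qquad A^e=\int\hat A(\nu)\big(e^{i\nu\cdot(X,\eta)}\big)^ed\nu .
\]
The last factor is a translation of size $h|\nu|$ in the phase space of $(x',w)$, so its norm is $\Oo(\langle\nu\rangle^{2N})$. Hence, for functions with a fixed compact support, $A^e$ is bounded in terms of finitely many derivatives of $A$.

The symbols $\rho_j$ are linear. The $\ell_\alpha$ are sums of linear functions and functions of $w$, and the latter commute with $A^e$. Consequently $\rho_j^eA^e-(\rho_jA)^e$, $[\rho_j^e,A^e]$ and $[\ell_\alpha^e,A^e]$ are $h$ times quantizations of combinations of first derivatives of $A$. So they are $\Oo(h)$ for $A=A_k$.

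Fix $\delta>0$, and put
\[
\gamma_\alpha=\frac{(g_t-H_0(\rho))\,\bar\ell_\alpha}{|\ell|^2+\delta^2}\in S(1),\qquad B_t=\sum_jA_j^e\,\iota_j+\sum_\alpha\gamma_\alpha^e\,\iota_\alpha .
\]
Lemma \ref{near} gives $|g_t-H_0(\rho)|\le C|\partial_wF_t|\le C|\ell|$. Therefore
\[
\Big|\sum_\alpha\ell_\alpha\gamma_\alpha-(g_t-H_0)\Big|\le\frac{C|\ell|\,\delta^2}{|\ell|^2+\delta^2}\le C\delta .
\]
All the commutators in \eqref{hom} are $\Oo_\delta(h)$. So \eqref{D2} and Lemma \ref{A} give
\begin{equation}\label{C2}
C_t=H_0^e+(g_t-H_0)^e+\Oo(\delta)+\Oo_\delta(h^{1/2})=g_t+\Oo(\delta)+\Oo_\delta(h^{1/2}).
\end{equation}

\subsection{End of the proof}
Let $U_0=\delta_*$, regarded as a current on the $(X,w)$-space. Then $\D_0U_0=0$. Its coefficient is independent of $X$, so its kernel is $\delta(x-x')\delta(\eta_*)$. Hence $\|U_0\|\le Ch^{-C}$ and $|||U_0|||\le Ch^{-C}e^{s/h}$.

Solve \eqref{ode} with the upper sign and $\varphi_t=0$. By \eqref{C2}, for small $h$ in our sequence,
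\[
\|U_1\|\le|||U_1|||\le Ch^{-C}e^{(s+C\delta)/h},
\]
with $C$ independent of $\delta$. By Lemma \ref{trans},
\begin{equation}\label{coh}
e^{-F_1/h}U_1=\delta_*-h\,d\big(e^{-F_0/h}\beta\big).
\end{equation}

Let $\kappa>0$ and $\lambda<\mm(F_1-\kappa|X|^2/2)$, and take $\mu_+$ from Lemma \ref{mu}. On its support $X$ is bounded, $F_1\ge\lambda$, and $F_t\ge|w|^2/C-C$. So $e^{-F_t/h}\mu_+$ is a Schwartz form, and for $t=1$ its seminorms are $\Oo(h^{-C}e^{-\lambda/h})$. The plane $\{\eta_*=0\}$ is complementary to $V_+$. Pairing \eqref{coh} with $\mu_+$, we obtain
\[
1=\Big|\int U_1\wedge e^{-F_1/h}\mu_+\Big|\le C'h^{-C'}e^{(s+C\delta-\lambda)/h}.
\]
Letting $h\to0$ and then $\delta\to0$ gives $\lambda\le s$. Thus $c(H)\le s$, which proves Proposition \ref{obs}. \qed

\section{Proofs of the theorems}\label{s6}

\begin{proof}[Proof of Theorems \ref{t2} and \ref{t3}]
Theorem \ref{t2}(i) follows from \eqref{I} and Proposition \ref{upper}, since the operators have index $0$. Combined with Proposition \ref{build}, it gives the first part of Theorem \ref{t3}. The second part is Proposition \ref{obs}.

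In Theorem \ref{t2}(ii) we may assume that $s\ge0$, the case $s<0$ being trivial. We may also assume that $\epsilon$ is small, since $\B(\epsilon,m)$ increases with $\epsilon$. Choose $s<s'<\I(z)$, and take $m$ from Proposition \ref{build}. If $\R_{\epsilon,m}(z,h)\le e^{s/h}$ along a sequence $h\to0$, then Propositions \ref{build} and \ref{obs} give $\I(z)\le s'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
A small change of $z$ can be absorbed in $q$. Hence the bound in Theorem \ref{t2}(i) is locally uniform in $z$, and this proves (i). Together with Theorem \ref{t2}(ii) it shows that $\I$ is upper semicontinuous, so $\mathfrak S(p)$ is closed.

For (ii) we may again take $\epsilon$ small. Let $s$ be large. Theorem \ref{t2}(ii) gives $m$ and, for each small $h$, a symbol $q\in\B(\epsilon/2,m)$ such that $A=P+q^w-z$ satisfies $\|A^{-1}\|>e^{s/h}$. If $A$ is not invertible, then it has a kernel, since its index is $0$.

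Otherwise \eqref{ell} and its adjoint version give $\|A^{-1}\|\le C+C\|\chi^WA^{-1}\chi^W\|$. So there are $X,X'\in\supp\chi$ and unit vectors $v,v'\in\CC^m$ such that
\[
\gamma=\langle A^{-1}(e_X\otimes v),\,e_{X'}\otimes v'\rangle\quad\text{satisfies}\quad|\gamma|\ge h^{2n}e^{s/h}/C .
\]
The operator $A-\gamma^{-1}\langle\cdot,e_{X'}\otimes v'\rangle\,e_X\otimes v$ annihilates $A^{-1}(e_X\otimes v)$. The Weyl symbol of the rank one term is a Gaussian. On $\Omega_a$ it is bounded by $e^{C/h}/|\gamma|$, with $C$ independent of $s$. If $s>C$, this is less than $\epsilon/2$ for small $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
(i) This is the usual energy--capacity argument, as in \cite{Vi}. Let $\mathrm e$ be the integral in the statement, and let $L$ be the displaced copy of $\RR^{2n}$. Then $|p-z|$ is bounded below on $L$, and $L\subset\Omega_b$ for some $b<a$. So we can choose $H$ of the form \eqref{H}, with $T>\mathrm e$, vanishing near $L$. It suffices to show that $c(H)\le\mathrm e$.

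Form the sum \eqref{F} for three consecutive groups of short steps: those of the flow of $G_t$, then the $M$ steps of $\phi_1$, then those of the flow of $-G_{1-t}$. Subtract $\kappa/2$ times the squared norm of the final position, and call the result $\Phi$.

The critical points of $\Phi$ are the trajectories which start at a real point and end on $\{\eta=\kappa X\}$. Since $\phi_t$ fixes $L$ pointwise, every trajectory from a real point retraces its path and returns to its starting point. So the only critical point is the trajectory from the origin. The critical value is its action, that is, the integral of $\eta\cdot dX$ plus the time integral of the Hamiltonian, and this is $0$. Hence $\mm(\Phi)=0$.

By the Hamilton--Jacobi equation, the generating function of each step lies between the time integrals, over that step, of the minimum and the maximum of its Hamiltonian. So deleting the generating functions of the first and third groups changes $\Phi$ by at most $\mathrm e$.

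Let $X$ be the position after the second group, and use the variables $v_j$ in the other two groups. After the deletion the first group contributes $\sum v_j\cdot\eta_j$. The third, together with the subtracted term, contributes
\[
\sum_jv_j\cdot\eta_j-\frac\kappa2\Big|X+\sum_kv_k\Big|^2=\sum_jv_j\cdot\Big(\eta_j-\kappa X-\frac\kappa2\sum_kv_k\Big)-\frac\kappa2|X|^2 .
\]
After a linear change of variables, what remains is thus $F_1-\kappa|X|^2/2$ plus a non-degenerate quadratic form in new variables. Hence $\mm(F_1-\kappa|X|^2/2)\le\mathrm e$ for every $\kappa$.

(ii) Let $c_0$ be given by Lemma \ref{ren} for $b_0=a/3$ and $b=2a/3$, and put $c_1=c_0/2$. The lower limit in the statement is non-negative. If the claim fails, there is $s$ with $0\le s<\min(\I(z),c_1r)$ such that $\|(P-z')^{-1}\|\le e^{s/h}$ for $|z'-z|\le r$, along a sequence $h\to0$. Cauchy's inequalities give $\|(rR)^l\|\le Ce^{s/h}$ for all $l$.

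Apply Lemma \ref{ren} to the $L^2$ norm, with $r/2$ in place of $r$ and with $\lambda=s$. It gives norms satisfying \eqref{norm} with any exponent $s'>s$. By Proposition \ref{obs} we get $\I(z)\le s$, a contradiction.
\end{proof}

\end{document}
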